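\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\tv}{d_{\rm TV}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}

\begin{document}
\title{The normal and the maximal order of integer complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The complexity $\|n\|$ of a positive integer $n$ is the least number of ones needed to write $n$ using addition and multiplication. We prove that there is a constant $c$ such that $\|n\|\sim c\log n$ for almost all $n$, and $\|n\|\leq (c+o(1))\log n$ for all $n$. Thus a typical integer is asymptotically as hard to write as the hardest one of its size. We also show that $c\geq 10/\log 30$, which raises the lower bound for almost all $n$ from $3.06\log_3 n$ to $3.23\log_3 n$. The method is to couple a uniform random integer with a multiplicative renewal process whose factors may be drawn from any sufficiently dense set.
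\end{abstract}

\section{Introduction}

Consider the formulas built from the number $1$ by addition, multiplication and brackets. The {\it complexity} $\|n\|$ of $n\in\NN$ is the least number of ones in a formula with value $n$. For example,
$$11=(1+1+1)(1+1+1)+1+1$$
is a shortest formula for $11$, so $\|11\|=8$. The notion goes back to Mahler and Popken \cite{MP}, and the question of its asymptotic behaviour was popularized by Guy (see \cite{Guy86} and Section F26 of \cite{Guy}). The classical bounds of Selfridge and Coppersmith are
\begin{equation}\label{classical}
3\log_3 n\leq \|n\|\leq 3\log_2 n,\qquad n\geq 2.
\end{equation}
They place the ratio $\|n\|/\log n$ between $2.73$ and $4.33$. The lower bound is attained at the powers of $3$.

Better upper bounds are known for almost all $n$, that is, on a set of natural density one. The standard method is to expand $n$ in a fixed base and to find a short formula for appending each digit. With base $24$ Isbell obtained $\|n\|\leq 3.475\log n$ (see \cite{Guy86}), and the computations in \cite{AL, Cordwell, Amano} lowered the constant to about $3.236$. Steinerberger \cite{Stein} and Shriver \cite{Shriver} analysed greedy algorithms by means of Markov chains. The strongest results known to us are those of Konyagin and Oganesyan \cite{KO}. They showed that the constant $3.236\ldots$ is asymptotically valid for all $n$, and they proved the first nontrivial lower bound,
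\begin{equation}\label{KOlower}
\|n\|\geq 3.06\log_3 n\qquad\text{for almost all }n.
\end{equation}
These estimates confine $\|n\|/\log n$ to an interval for almost all $n$. They leave open whether the ratio concentrates at a point, and whether the average or the maximum of $\|n\|$ over $n\leq x$ is asymptotic to a multiple of $\log x$.

We answer these questions affirmatively, with the same constant in all three cases. There is a number $c$ such that
\begin{equation}\label{intro}
\limsup_{n\to\infty}\frac{\|n\|}{\log n}=c
\qquad\text{and}\qquad
\frac{\|n\|}{\log n}\to c\ \text{ along a set of density one}.
\end{equation}
The integers $n\leq x$ with $\|n\|\leq(c-\varepsilon)\log n$ number $O(x^{1-\delta})$ for some $\delta=\delta(\varepsilon)>0$, and expansions in a fixed base come arbitrarily close to $c$. We also improve the constant in \eqref{KOlower} to $3.23$.

The inequality $\|ab\|\leq\|a\|+\|b\|$ does not lead to \eqref{intro} by the usual subadditivity argument, because a typical large integer is not a product of factors of a prescribed size. Our way around this has a parallel in the work of Gnedin, Iksanov and Marynych \cite{GIM} on the order of a random permutation. They approximate an arithmetic functional by a sum over the steps of a regenerative stick-breaking process, and they control the error by the first two moments of certain divisibility counts. In their model regeneration is part of the definition. We show that it can be imposed on a uniform random integer: at the price of small remainders, such an integer breaks into independent factors taken from any dense enough set. So if many integers of one size have short formulas, then almost all larger integers have formulas which are nearly as efficient. For the passage from almost all integers to all integers we construct a suitable base, and then use the idea of \cite{KO} that division by an auxiliary integer makes the digits equidistributed.

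Section \ref{Model} describes the stick-breaking construction, and Section \ref{Main} states the results for a general class of cost functions. In Section \ref{approx} we show that the construction is close in total variation to a uniform integer. Section \ref{asympt} applies this first to typical integers and then to all integers. An equidistribution lemma and the numerical estimate behind the constant $3.23$ are proved in the Appendix.

\section{Integers derived from stick-breaking}\label{Model}

Put $\NN_0:=\NN\cup\{0\}$. We call $f:\NN_0\to[0,\infty)$ a {\it cost function} if, for some constant $K\geq1$,
\begin{eqnarray}
f(am+r)&\leq& f(a)+f(m)+f(r),\qquad a,r\in\NN_0,\ m\in\NN,\label{sub}\\
f(n)&\leq& K\log(n+1),\qquad n\in\NN_0.\label{growth}
\end{eqnarray}
With the convention $\|0\|:=0$, the complexity is a cost function with $K=5$.

\paragraph{The construction}
Let $V$ be uniform on $[0,1)$, and put $U_x:=\lfloor xV\rfloor$ for real $x\geq1$. When $x$ is an integer, $U_x$ is uniform on $\{0,\dots,x-1\}$. The parameters of the construction are an integer $y\geq2$, a nonempty set $S$ of integers in $(y,2y]$, and an integer $R$ with $1\leq R\leq y$. Write
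$$\sigma:=\frac{|S|}{y},\qquad s:=\sum_{m\in S}\frac1m\ \geq\ \frac\sigma2 .$$
Let $M_1,M_2,\ldots$ and $\xi_1,\xi_2,\ldots$ be mutually independent and independent of $V$. The {\it remainders} $\xi_i$ are uniform on $\{0,\dots,R-1\}$, and the {\it factors} $M_i$ have the law
$$\PP\{M_i=m\}=\frac1{ms},\qquad m\in S.$$
For $j\in\NN_0$ define
$$Q_j:=M_1\cdots M_j,\qquad Y_j:=\sum_{i=1}^j\xi_iQ_{i-1},\qquad X_{x,j}:=Q_j\Big\lfloor \frac{xV}{Q_j}\Big\rfloor+Y_j .$$
The points $x/Q_j$ form a multiplicative renewal process, obtained by breaking a stick of length $x$ with the factors $1/M_i$. Since $\xi_i<M_i$, we have $0\leq Y_j<Q_j$, and $\xi_1,\dots,\xi_j$ are the last $j$ digits of $X_{x,j}$ in the mixed radix $M_1,\dots,M_j$. Note that $X_{x,0}=U_x$. The definition gives at once the following property.
\begin{itemize}
\item {\it Regeneration}: for $j\geq1$ and $x\geq 2y$, given $M_1=m$ and $\xi_1=r$, the variable $X_{x,j}$ has the law of $mX_{x/m,\,j-1}+r$.
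\end{itemize}

\paragraph{The cost of a path}
We have $aQ_j+Y_j=\xi_1+M_1(\xi_2+\dots+M_{j-1}(\xi_j+M_ja)\dots)$. Hence \eqref{sub} and \eqref{growth} yield
\begin{equation}\label{path}
f(aQ_j+Y_j)\leq f(a)+\sum_{i=1}^jf(M_i)+jK\log R,\qquad a\in\NN_0.
\end{equation}
The sum on the right is a separable statistic of the factors, in the terminology of \cite{GIM}. The last term is a perturbation, which is small compared with $\log Q_j\geq j\log y$ when $\log R$ is small compared with $\log y$.

\section{Main results}\label{Main}

For a cost function $f$, an integer base $B\geq2$ and a digit $d\in\{0,\dots,B-1\}$, put
$$\Delta(B,d):=\sup_{a\in\NN}\big(f(aB+d)-f(a)\big),\qquad
\kappa(B):=\frac{1}{B\log B}\sum_{d=0}^{B-1}\Delta(B,d).$$
Thus $\Delta(B,d)$ is the price of appending the digit $d$. It lies between $-f(1)$ and $f(B)+f(d)$. For $f=\|\cdot\|$, the computations in fixed bases quoted in the Introduction are upper bounds for particular values $\kappa(B)$.

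\begin{thm}\label{main}
For every cost function $f$ there is a constant $c\in[0,K]$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\displaystyle\limsup_{n\to\infty} f(n)/\log n=c$.
\item[\rm(b)] There is $C>0$, depending only on $K$, such that for all $x\geq2$ and $t\geq0$,
$$\#\{1\leq n\leq x:\ f(n)\leq c\log n-t\}\leq C\,x\,(\log x)\,e^{-t/C}.$$
\item[\rm(c)] $\displaystyle c=\inf_{B\geq2}\kappa(B)$.
\end{itemize}
In particular, $f(n)/\log n\to c$ along a set of natural density one.
\end{thm}

The proof has two steps. We first show that $X_{x,j}$ is a good approximation to $U_x$, whatever the shape of $S$. Then we take for $S$ a set of integers of low cost and use \eqref{path}. For the complexity itself we add an explicit bound, proved by a separate counting argument.

\begin{thm}\label{main2}
For $f=\|\cdot\|$ the constant of Theorem \ref{main} satisfies
$$c\geq \frac{10}{\log 30}=2.940\ldots$$
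Consequently, $\|n\|>3.23\log_3n$ for almost all $n$.
\end{thm}

We do not determine the value of $c$, and we obtain no rate of convergence in part (a) of Theorem \ref{main}.

\paragraph{Example: integer complexity}
Theorem \ref{main} gives
$$\frac1x\sum_{n\leq x}\|n\|\ \sim\ \max_{n\leq x}\|n\|\ \sim\ c\log x,\qquad x\to\infty.$$
Let $e_k$ be the least integer of complexity $k$; its growth was studied numerically in \cite{Iraids}. Since $\|n+1\|\leq\|n\|+1$, we have $\max_{n\leq e_k}\|n\|=k$. Hence $e_k^{1/k}$ converges, with limit $e^{1/c}$.

Taking $t=3C\log\log x$ in (b) leaves only $O(x/\log^2x)$ exceptions. Therefore $\|n\|\geq c\log n-O(\log\log n)$ for almost all $n$, and $\|p\|\sim c\log p$ for almost all primes $p$. Since $2/\log2<10/\log 30$ and $\|2^k\|\leq2k$, the powers of $2$ are cheaper than typical integers of the same size by a constant factor.

By (a) and (b), a bound $\|n\|\leq\gamma\log n$ on any set of positive upper density extends to all $n$, up to $o(\log n)$. Shriver \cite{Shriver} shows that $\|n\|\leq 3.53\log_3n$ on a set of logarithmic density one. Combined with that result, Theorem \ref{main} gives $\|n\|\leq 3.214\log n$ for all large $n$, in place of the constant $3.236\ldots$ of \cite{KO}. Shriver's bound is not used elsewhere in the paper.

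\paragraph{Example: further operations}
Allow finitely many additional binary operations in the formulas, such as subtraction, division or exponentiation. The least number of ones needed to write $n$ is again a cost function, so Theorem \ref{main} applies. The constant $c$ is positive, because the number of formulas with $k$ ones grows at most exponentially in $k$.

\section{Approximation of $U_x$ by $X_{x,j}$}\label{approx}

Write $n\bmod m$ for the least nonnegative residue, and for $n\in\NN_0$ set
$$D_n:=\#\{m\in S:\ n\bmod m<R\}.$$
This is the number of pairs $(m,r)$ with $m\in S$, $0\leq r<R$ and $m\mid n-r$. Its mean value is $Rs$. The implied constants in this section are absolute.

\begin{lemma}\label{variance}
For $x\geq y^4$,
$$\frac1x\sum_{0\leq n<x}(D_n-Rs)^2=O(R\log y).$$
\end{lemma}

\begin{proof}
We have $D_n-Rs=\sum_{m\in S}\psi_m(n)$, where $\psi_m(n):=1_{\{n\bmod m<R\}}-R/m$. Take $m,m'\in S$ and put $g:=\gcd(m,m')$. The function $\psi_m\psi_{m'}$ is bounded by $1$ in absolute value and has period $mm'/g\leq4y^2$.

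By the Chinese remainder theorem, the number of $n$ in one period with $n\bmod m<R$ and $n\bmod m'<R$ equals the number of pairs $0\leq r,r'<R$ with $r\equiv r'\pmod g$. This is at most $R(R/g+1)$. So the mean of $\psi_m\psi_{m'}$ over a period is at most
$$\frac{g}{mm'}\,R\Big(\frac Rg+1\Big)-\frac{R^2}{mm'}=\frac{gR}{mm'}.$$
The range $0\leq n<x$ contains at most $2x$ integers. Splitting it into full periods and one incomplete period gives
$$\sum_{0\leq n<x}\psi_m(n)\psi_{m'}(n)\leq \frac{2xgR}{mm'}+4y^2.$$
Furthermore,
$$\sum_{m,m'\in S}\frac{\gcd(m,m')}{mm'}\leq\frac1{y^2}\sum_{g\leq2y}g\Big(\frac{2y}g\Big)^2\leq4(1+\log2y).$$
Since $|S|\leq y$, the sum in the lemma is at most $8xR(1+\log 2y)+4y^4$, and the claim follows.
\end{proof}

For integer-valued random variables $X$ and $X'$ let
$$\tv(X,X'):=\sum_n\big(\PP\{X=n\}-\PP\{X'=n\}\big)^+$$
be the total variation distance between their laws.

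\begin{lemma}\label{coupling}
There is an absolute constant $C_0$ such that, with
\begin{equation}\label{eta}
\eta:=\frac{C_0}{\sigma}\Big(\frac{\log y}{R}\Big)^{1/2},
\end{equation}
we have $\tv(U_x,X_{x,j})\leq j\eta$ for all $j\in\NN$ and $x\geq y^4(2y)^{j-1}$.
\end{lemma}

\begin{proof}
Let $j=1$, and let $n$ be an integer with $0\leq n\leq x-2y$. Then $\PP\{U_x=n\}=1/x$. The event $X_{x,1}=n$ occurs if and only if, for one of the $D_n$ integers $m\in S$ with $n\bmod m<R$,
$$M_1=m,\qquad \xi_1=n\bmod m,\qquad \lfloor xV/m\rfloor=\lfloor n/m\rfloor .$$
These three events are independent. The last has probability $m/x$, because $m(\lfloor n/m\rfloor+1)\leq n+2y\leq x$. Their intersection therefore has probability $1/(Rsx)$, whatever the value of $m$, and
$$\PP\{X_{x,1}=n\}=\frac{D_n}{Rsx}.$$
Also $\PP\{U_x>x-2y\}\leq2y/x\leq 2y^{-3}$. By the Cauchy--Schwarz inequality and Lemma \ref{variance},
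$$\tv(U_x,X_{x,1})\leq\frac1x\sum_{0\leq n<x}\Big|1-\frac{D_n}{Rs}\Big|+\frac2{y^3}
=O\Big(\frac{\sqrt{R\log y}}{Rs}\Big)+\frac{2}{y^3}.$$
As $s\geq\sigma/2$, $\sigma\leq1$ and $R\leq y$, this is at most $\eta$ for a suitable $C_0$.

For $j\geq2$ we use induction. Given $M_1=m$ and $\xi_1=r$, regeneration shows that $X_{x,1}$ and $X_{x,j}$ have the laws of $mU_{x/m}+r$ and $mX_{x/m,\,j-1}+r$. Since $x/m\geq y^4(2y)^{j-2}$, these laws are within $(j-1)\eta$ of each other. Hence $\tv(X_{x,1},X_{x,j})\leq(j-1)\eta$, and the triangle inequality completes the proof.
\end{proof}

\section{Asymptotics of $f(n)$}\label{asympt}

Fix a cost function $f$ and define
\begin{equation}\label{cdef}
c:=\inf\{\gamma\geq0:\ f(n)\leq\gamma\log n\ \text{ for almost all }n\}.
\end{equation}
By \eqref{growth} we have $0\leq c\leq K$. In Subsection \ref{typical} we show that no dense set of integers can be much cheaper than $c\log n$. In Subsection \ref{bases} we compare $c$ with the numbers $\kappa(B)$. The theorems are deduced in Subsection \ref{proofs}.

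\subsection{Results for typical integers}\label{typical}

\begin{lemma}\label{renewal}
Let $y$, $S$, $R$ be as in Section \ref{Model}, and suppose that $f(m)\leq\gamma\log m$ for all $m\in S$. Put $\gamma':=\gamma+K\log R/\log y$. Then, with $\eta$ as in \eqref{eta},
$$u(x):=\PP\{f(U_x)>\gamma'\log x+5K\log y\}\leq\eta\,\frac{\log x}{\log y},\qquad x\geq1.$$
\end{lemma}

\begin{proof}
Note that $\gamma\geq0$, since $f\geq0$. For $x<y^4$ we have $f(U_x)\leq K\log(x+1)\leq5K\log y$, so $u(x)=0$. Let $x\geq y^4$. Since $M_1>y$, inequality \eqref{path} gives
$$f(X_{x,1})\leq f\big(\lfloor xV/M_1\rfloor\big)+\gamma'\log M_1.$$
Conditioning on $M_1$ and applying Lemma \ref{coupling} with $j=1$, we obtain the recursive inequality
$$u(x)\leq\eta+\EE\,u(x/M_1).$$
Here $1\leq x/M_1<x/y$, so the claim follows by induction on $\lfloor\log x/\log y\rfloor$.
\end{proof}

Lemma \ref{renewal} is useful only in a bounded range of $x$. We now apply it at a rapidly increasing sequence of scales. The losses are summable, as in the subadditivity lemma of de Bruijn and Erd\H{o}s \cite{dBE}.

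\begin{lemma}\label{bootstrap}
There are an absolute constant $y_*$ and a constant $C_1$ depending only on $K$ with the following property. If $y\geq y_*$ is an integer, $\sigma\in(0,1]$, and $f(m)\leq\gamma\log m$ for at least $\sigma y$ integers $m\in(y,2y]$, then
$$c\leq\gamma+C_1\,\frac{\log(\sigma^{-1}\log y)}{\log y}.$$
\end{lemma}

\begin{proof}
Put $y_1:=y$, $\gamma_1:=\gamma$, $\sigma_1:=\sigma$, and $\sigma_j:=1/2$ for $j\geq2$. For $j\geq 1$ define $\ell_j:=\log y_j$ and
$$R_j:=\lceil\sigma_j^{-2}\ell_j^{10}\rceil,\qquad y_{j+1}:=\lceil\exp(\ell_j^2)\rceil,\qquad
\gamma_{j+1}:=\gamma_j+\frac{K(\log R_j+8)}{\ell_j}.$$
If $R_1>y$, then $10\log(\ell_1/\sigma)>\ell_1$, and the claim follows from $c\leq K$ and $\gamma\geq0$ provided that $C_1\geq10K$. So assume that $R_1\leq y$. For $y_*$ large we also have $R_j\leq y_j$ for all $j\geq2$.

We show by induction that $f(m)\leq\gamma_j\log m$ for at least $\sigma_jy_j$ integers $m\in(y_j,2y_j]$. Suppose this holds for some $j$. Apply Lemma \ref{renewal} to the set of these integers, with $R=R_j$, so that $\eta\leq C_0\ell_j^{-9/2}$. For $\ell_j^2\leq\log x\leq\ell_j^5$ we have $5K\ell_j\leq 5K(\log x)/\ell_j$, and therefore
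\begin{equation}\label{range}
\PP\Big\{f(U_x)>\Big(\gamma_j+\frac{K(\log R_j+5)}{\ell_j}\Big)\log x\Big\}\leq C_0\,\ell_j^{-1/2}.
\end{equation}
Take $x=2y_{j+1}+1$, which lies in this range. If $y_*$ is large, the event in \eqref{range} involves at most half of the integers $m\in(y_{j+1},2y_{j+1}]$. For every $m$ in this interval, \eqref{growth} gives
$$\frac{f(m)}{\log m}-\frac{f(m)}{\log x}=\frac{f(m)}{\log m}\cdot\frac{\log(x/m)}{\log x}\leq\frac{2K\log2}{\log x}\leq\frac{3K}{\ell_j}.$$
Hence $f(m)\leq\gamma_{j+1}\log m$ for at least half of them, which completes the induction.

Let $\gamma_\infty:=\lim_j\gamma_j$. For $y_*$ large we have $\log R_j\leq11\log(\ell_j/\sigma_j)$, and $\ell_{j+1}\geq\ell_j^2$. It follows that
$$\gamma_\infty-\gamma=K\sum_{j\geq1}\frac{\log R_j+8}{\ell_j}=O\Big(K\,\frac{\log(\ell_1/\sigma)}{\ell_1}\Big).$$
Since $\ell_{j+1}^2\leq\ell_j^5$, the ranges of validity of \eqref{range} cover all large $x$. Thus $\PP\{f(U_x)>\gamma_\infty\log x\}\to0$ as $x\to\infty$. Almost all $n<x$ satisfy $\log n\sim\log x$, so $c\leq\gamma_\infty$ by \eqref{cdef}.
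\end{proof}

\subsection{Results for expansions in a fixed base}\label{bases}

The factors $M_i$ vary with the integer being expanded, whereas a base must be the same for all integers. To reconcile the two we take factors free of large primes. Then the law of large numbers nearly determines the prime factorization of their product.

\begin{lemma}\label{goodbase}
$\inf_{B\geq2}\kappa(B)\leq c$.
\end{lemma}

\begin{proof}
Fix $\varepsilon\in(0,1)$ and let $y$ be a large integer. Put
$$z:=y^{\varepsilon/14},\qquad R:=\lfloor y^\varepsilon\rfloor,\qquad T:=\lfloor z^6\rfloor.$$
Let $S$ be the set of integers $m\in(y,2y]$ which have no prime factor above $z$ and satisfy $f(m)\leq(c+\varepsilon)\log m$.

By Dickman's theorem (see \cite{Ten}, Chapter III.5), for fixed $v\geq1$ the integers up to $x$ with no prime factor above $x^{1/v}$ number $(\rho(v)+o(1))x$, where $\rho$ is positive and continuous. By \eqref{cdef}, the condition on $f(m)$ excludes only $o(y)$ integers. Hence $\sigma\to\rho(14/\varepsilon)>0$ as $y\to\infty$, and by \eqref{eta}
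\begin{equation}\label{Teta}
T\eta=O_\varepsilon\big(z^{-1}\sqrt{\log y}\,\big)\to0.
\end{equation}

Let $v_p$ denote the exponent of the prime $p$, and let $\mu_p:=\EE\,v_p(M_1)$. Define the base $B$ and the event $G$ by
$$B:=\prod_{p\leq z}p^{\lceil T\mu_p+z^4\rceil},\qquad
G:=\big\{|v_p(Q_T)-T\mu_p|\leq z^4\ \text{ for all }p\leq z\big\}.$$
The variable $v_p(Q_T)$ is a sum of $T$ independent terms with values in $[0,\log_22y]$. By Chebyshev's inequality,
\begin{equation}\label{Gc}
\PP(G^c)\leq z\cdot\frac{T(\log_22y)^2}{z^8}\to0.
\end{equation}
On $G$ the number $Q_T$ divides $B$, so $\log B\geq T\log y$. Moreover, on $G$,
$$\log(B/Q_T)\leq(2z^4+1)\,z\log z=o(T).$$
Hence, for large $y$, on $G$ we have
\begin{equation}\label{waste}
\log(B/Q_T+1)\leq\varepsilon\log B\qquad\text{and}\qquad T\log R\leq\varepsilon\log B.
\end{equation}

Call a digit $d\in\{0,\dots,B-1\}$ {\it cheap} if $\Delta(B,d)\leq(c+\varepsilon+3K\varepsilon)\log B$. We claim that on $G$ the digit $d:=X_{x,T}\bmod B$ is cheap. Indeed, $d\equiv Y_T\pmod{Q_T}$ and $0\leq Y_T<Q_T$, so $d=d'Q_T+Y_T$ with $0\leq d'<B/Q_T$. For every $a\in\NN$,
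$$aB+d=\big(aB/Q_T+d'\big)Q_T+Y_T.$$
By \eqref{path}, \eqref{sub} and the choice of $S$,
$$f(aB+d)-f(a)\leq f(B/Q_T)+f(d')+(c+\varepsilon)\log Q_T+TK\log R.$$
The claim now follows from \eqref{growth} and \eqref{waste}.

Choose for $x$ a multiple of $B$ with $x\geq y^4(2y)^{T-1}$. Then $U_x\bmod B$ is uniform on the digits. By Lemma \ref{coupling}, the proportion of digits which are not cheap is at most $T\eta+\PP(G^c)$. By \eqref{Teta} and \eqref{Gc}, this is at most $\varepsilon$ for large $y$. Every digit satisfies $\Delta(B,d)\leq f(B)+f(d)\leq4K\log B$. Thus $\kappa(B)\leq c+\varepsilon+7K\varepsilon$, and $\varepsilon$ is arbitrary.
\end{proof}

The next lemma is, in substance, the transfer from almost all integers to all integers found by Konyagin and Oganesyan \cite{KO}. We include a proof for general cost functions.

\begin{lemma}\label{alln}
For every $B\geq2$ we have $\limsup_{n\to\infty}f(n)/\log n\leq\kappa(B)$.
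\end{lemma}

\begin{proof}
Fix $\varepsilon\in(0,1/2)$ and let $n$ be large. Put $H:=\lfloor n^\varepsilon\rfloor$, and let $I$ be the largest integer with $B^I\leq n/H^2$. Then $I\log B=(1-2\varepsilon+o(1))\log n$.

For an integer $k\in(H,2H]$ and $0\leq i\leq I$ put $n_i:=\lfloor n/(kB^i)\rfloor$. With $\{\cdot\}$ denoting the fractional part,
$$n_{i-1}=Bn_i+d_i(k),\qquad d_i(k):=\Big\lfloor B\Big\{\frac{n}{kB^i}\Big\}\Big\rfloor,\qquad 1\leq i\leq I.$$
Also $1\leq n_I\leq BH$ and $n=kn_0+(n\bmod k)$. By \eqref{sub}, \eqref{growth} and the definition of $\Delta$,
$$f(n)\leq\sum_{i=1}^I\Delta(B,d_i(k))+K\log(BH+1)+2K\log(2H+1).$$
We average this inequality over $k$. Each of the numbers $n/B^i$, $1\leq i\leq I$, lies in $[H^2,H^{2/\varepsilon}]$. By Lemma \ref{equi}, the average of $\Delta(B,d_i(k))$ is therefore $\kappa(B)\log B+o(1)$, uniformly in $i$. Hence
$$\limsup_{n\to\infty}\frac{f(n)}{\log n}\leq(1-2\varepsilon)\kappa(B)+3K\varepsilon,$$
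and it remains to let $\varepsilon\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Theorem \ref{main2}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c$ be given by \eqref{cdef}. This definition, Lemma \ref{alln} and Lemma \ref{goodbase} give, in turn,
$$c\leq\limsup_{n\to\infty}\frac{f(n)}{\log n}\leq\inf_{B\geq2}\kappa(B)\leq c.$$
This proves (a) and (c).

For (b), let $y\geq y_*$ be a power of $2$. Suppose that exactly $\sigma y>0$ integers $m\in(y,2y]$ satisfy $f(m)\leq c\log m-t$. These integers satisfy $f(m)\leq\gamma\log m$ with $\gamma:=c-t/\log2y$. By Lemma \ref{bootstrap},
$$\frac{t}{\log2y}\leq C_1\,\frac{\log(\sigma^{-1}\log y)}{\log y},
\qquad\text{and so}\qquad\sigma\leq(\log y)\,e^{-t/(2C_1)}.$$
Summing over the powers of $2$ with $y_*\leq y<x$ gives at most $2x(\log x)e^{-t/(2C_1)}$ integers. The remaining integers are at most $2y_*$. They are counted only when $t\leq K\log2y_*$, so they can be absorbed by enlarging $C$. This proves (b).

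The last assertion of the theorem follows from (a) and from (b) with $t=2C\log\log x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\gamma<10/\log30$. Every $n\in(x,2x]$ with $\|n\|\leq\gamma\log x$ satisfies
$$n^9\,30^{-\|n\|}\geq x^{9-\gamma\log30}.$$
By Lemma \ref{series}, there are $O(x^{\gamma\log30-9})=o(x)$ such integers. In view of \eqref{cdef}, this shows that $c\geq\gamma$. Hence $c\geq10/\log30$. The second assertion follows from Theorem \ref{main}, because $10\log3/\log30>3.23$.
\end{proof}

\section{Appendix}

The first lemma was used in the proof of Lemma \ref{alln}.

\begin{lemma}\label{equi}
Fix $A\geq2$ and an integer $B\geq2$. As the integer $H$ tends to infinity, the proportion of integers $k\in(H,2H]$ with $\lfloor B\{t/k\}\rfloor=d$ tends to $1/B$, uniformly in $d\in\{0,\dots,B-1\}$ and in real $t\in[H^2,H^A]$.
\end{lemma}

\begin{proof}
It is enough to treat an arbitrary sequence $t=t(H)\in[H^2,H^A]$. By Weyl's criterion, we must show that for each fixed $h\in\NN$ the function $\phi(v):=ht/v$ satisfies
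$$\Sigma:=\sum_{H<k\leq2H}e^{2\pi i\phi(k)}=o(H).$$
We use van der Corput's estimate (\cite{Tit}, Theorems 5.9, 5.11 and 5.13). It states that if $j\geq2$, $J:=2^{j-1}$, and a smooth real function $\phi$ satisfies $\lambda\leq|\phi^{(j)}|\leq\beta\lambda$ on $[H,2H]$, then
$$\Sigma=O_{j,\beta}\big(H\lambda^{1/(2J-2)}+H^{1-2/J}\lambda^{-1/(2J-2)}\big).$$

Write $ht=H^\theta$, so that $2\leq\theta\leq A+1$ for large $H$. Let $j$ be an integer nearest to $\theta$; then $2\leq j\leq A+2$. The hypothesis holds with $\lambda=j!\,ht\,(2H)^{-j-1}$ and $\beta=2^{j+1}$. Up to constants depending on $A$, this $\lambda$ lies between $H^{-3/2}$ and $H^{-1/2}$. Therefore
$$\Sigma=O_A\big(H^{1-1/(4J-4)}+H^{1-2/J+3/(4J-4)}\big).$$
Since $J\geq2$, we have $3/(4J-4)\leq3/(2J)$. As $J$ is bounded in terms of $A$, both terms are $o(H)$.
\end{proof}

The second lemma is the counting estimate behind Theorem \ref{main2}. Its proof uses the standard reductions to multiplicatively irreducible numbers and to sums without small summands (compare \cite{AZ}). The only numerical input is the list of complexities up to $36$.

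\begin{lemma}\label{series}
The series $\sum_{n\geq2}n^9\,30^{-\|n\|}$ converges.
\end{lemma}

\begin{proof}
Put $w(n):=n^9\,30^{-\|n\|}$ for $n\geq2$, and $w(1):=1$. By \eqref{classical} we have $27^{\|n\|}\geq n^9$, so $w(n)<1$ for $n\geq2$. Call $m\geq2$ {\it irreducible} if $\|m\|<\|a\|+\|b\|$ whenever $m=ab$ with $a,b\geq2$. By induction, every $n\in\NN$ is a product of irreducible numbers $m_i$ with $w(n)=\prod_iw(m_i)$. Hence
\begin{equation}\label{euler}
\sum_{n\leq N}w(n)\leq\prod_{\substack{m\leq N\\ m\ \text{irreducible}}}(1-w(m))^{-1}.
\end{equation}

{\it Small numbers.} The complexities up to $36$ are found from the recursion
$$\|n\|=\min\{\|a\|+\|b\|:\ a,b<n,\ \ a+b=n\ \text{ or }\ ab=n\};$$
see also \cite{Guy86}. For composite $n\leq36$ the complexity is the sum of the complexities of the prime factors, counted with multiplicity. So the irreducible numbers up to $36$ are the primes. Their data are as follows, with $10^4w(p)$ rounded up.
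\begin{center}
\begin{tabular}{c|ccccccccccc}
$p$ & 2&3&5&7&11&13&17&19&23&29&31\\ \hline
$\|p\|$ & 2&3&5&6&8&8&9&9&11&11&11\\
$10^4w(p)$ & 5689&7290&804&554&36&162&61&164&2&9&15
\end{tabular}
\end{center}
Direct computation gives
\begin{equation}\label{numbers}
\prod_{p\leq31}(1-w(p))^{-1}<10.31,\qquad \sum_{n\leq35}w(n)=5.43\ldots>5.4.
\end{equation}

{\it Large irreducible numbers.} Let $m\geq37$ be irreducible. The last operation in a shortest formula for $m$ is an addition, since multiplication by $1$ is never optimal. Thus $m=a+b$ with $a\geq b\geq1$ and $\|m\|=\|a\|+\|b\|$.

If $b\leq5$, then $\|b\|=b$, so $\|m-1\|\leq\|a\|+b-1=\|m\|-1$. Consequently,
\begin{equation}\label{case1}
w(m)\leq\frac1{30}\Big(\frac{37}{36}\Big)^9w(m-1)\leq0.0427\,w(m-1).
\end{equation}
If $b\geq6$, then, as $a\geq19$,
\begin{equation}\label{case2}
w(m)=\Big(\frac1a+\frac1b\Big)^9w(a)w(b)\leq4^{-9}\,w(a)w(b).
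\end{equation}
In both cases $w(m)\leq0.0427$, which implies $-\log(1-w(m))\leq1.023\,w(m)$.

{\it The induction.} Let $\Lambda_N$ be the sum of $w(m)$ over the irreducible $m$ with $37\leq m\leq N$, so that $\Lambda_{36}=0$. Let $N\geq37$ and suppose that $\Lambda_{N-1}\leq0.7$. By \eqref{euler} and \eqref{numbers},
\begin{equation}\label{total}
\sum_{n\leq N-1}w(n)\leq10.31\,e^{1.023\cdot0.7}<21.1.
\end{equation}
For $37\leq m\leq N$, the number $m-1$ in \eqref{case1} lies in $[36,N-1]$, and the numbers $a,b$ in \eqref{case2} are at most $N-1$. Summing these two inequalities and using \eqref{numbers} and \eqref{total}, we get
$$\Lambda_N\leq0.0427\,(21.1-5.4)+4^{-9}\cdot21.1^2<0.68.$$
Thus $\Lambda_N\leq0.7$ for all $N$. Therefore \eqref{total} holds for all $N$, and the series converges.
\end{proof}

\end{document}
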